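# Generalized varying coefficient regression under arbitrary designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies uniform inference in generalized additive, varying coefficient and interaction models when nothing is assumed about the covariates. Let the component functions have Hölder smoothness $s$ and at most $q$ arguments. For every design of size $n$ we construct a simultaneous confidence band whose $i$th largest width is at most $i^{-s/(2s+q)}n^{o(1)}$. Up to the last factor, this cannot be improved even for a single function of $q$ variables. We obtain a corresponding band on the whole covariate space under every design distribution, and we determine the design-free minimax exponent in every $L_p$-norm. The estimator solves weighted quasi-likelihood equations. Its analysis rests on a general theorem on the localization of weighted projections. Finally, we show that the factor $n^{o(1)}$ cannot be replaced by a power of $\log n$, already for three additive components.

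## 1. Introduction

The flexible varying coefficient model of Lee, Mammen and Park (2012) lets each covariate act both as a multiplier and as an argument of coefficient functions. It is a special case of the model

$$g(m(x))=\eta(x)=\sum_{j=1}^J a_j(x)\,f_j(z_j(x)),\qquad m(x)=E(Y\mid X=x). \tag{1.1}$$

Here $x$ lies in an arbitrary measurable space $\mathcal X$. The link $g$ and the measurable maps $a_j:\mathcal X\to[-1,1]$ and $z_j:\mathcal X\to[0,1]^q$ are known, and the functions $f_j$ are unknown. The flexible model with bounded covariates has $q=1$, with coordinates of $x$ as $a_j$ and $z_j$. Generalized additive models and functional ANOVA models of order $q$ are also of this form.

Such models are used because they avoid the curse of dimensionality. According to the dimensionality reduction principle of Stone (1985, 1986), $\eta$ should be estimable at the rate $n^{-\rho}$, where

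$$\rho=s/(2s+q)$$

and $s$ is the smoothness of the components. For pointwise and uniform errors, this principle has been established under conditions on the design. Lee, Mammen and Park (2012), for example, compare the joint law of the covariates with the product of its marginals and require a differentiable density. These conditions exclude covariates that are concentrated near a curve, are tied by constraints, or appear only in few combinations.

In this paper we remove all conditions on the design. The components $f_j$ are then not identifiable, so the object of inference is $\eta$, or equivalently $m$. We prove the following.

1. For every fixed design there is a simultaneous confidence band for $\eta$ whose $i$th largest width is at most $i^{-\rho}n^{o(1)}$. In particular, the width is $n^{-\rho+o(1)}$ at all but a vanishing fraction of the design points (Theorem 2).
2. For every design distribution there is such a band on all of $\mathcal X$. The minimax exponent in $L_p$, over all design distributions, is $\min(\rho,1/p)$ (Theorem 3 and Corollary 2).
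3. For three additive components there is a design at every point of which the minimax error exceeds $n^{-\rho}\exp(c'\sqrt{\log n})$ for some $c'>0$ (Theorem 4).

Thus the principle holds under every design as a statement about exponents, but it can fail by more than any power of $\log n$.

Design-free rates in $L_2$ are classical and follow from entropy bounds; see van de Geer (2000). They do not give confidence intervals, because the points at which the error is large depend on the unknown function. The difficulty is the bias. Consider a sieve with mesh $1/k$, whose approximation error is $k^{-s}$. A least squares fit multiplies this error by the absolute row sums of the hat matrix. In general these sums are bounded only by the square root of the dimension, here $k^{q/2}$, and Lattimore, Szepesvári and Weisz (2020) showed that a factor of this kind is unavoidable for general linear models. The resulting length is $n^{-(2s-q)/(4s)}$ for $s>q/2$, and no rate is obtained for $s\le q/2$. For Lipschitz additive models this gives $n^{-1/4}$, where we obtain $n^{-1/3+o(1)}$. For Lipschitz pairwise interactions it gives no rate, where we obtain $n^{-1/4+o(1)}$.

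Earlier works on pointwise and uniform inference include Mammen, Linton and Nielsen (1999), Horowitz and Mammen (2004), Yu, Park and Mammen (2008), Gregory, Mammen and Wahl (2021) and Kim and Choi (2026). Ferrere, Gamboa and Loubes (2026) studied minimax rates under unknown dependent designs. All of these impose regularity on the design. Gaïffas (2005) gave design-adaptive bands for one univariate function. For the identity link, Donoho (1994) and Armstrong and Kolesár (2018) characterized optimal intervals under any design by a modulus of continuity, which leaves open how large that modulus is in model (1.1). The published result closest to our method is that of Schild, Rao and Srivastava (2018). They showed that the transfer current matrix of any graph has polylogarithmic absolute row sums on average. In our terms, this is the case of two piecewise constant components and the identity link.

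## 2. Localization of weighted projections

Throughout the paper $n\ge3$, and $R$ denotes a quantity of the form

$$R=\exp\{C(\log n)^{1-c}\},\qquad c=\frac{1}{(J+1)2^{J+1}} .$$

The constant $C$ may change from line to line. It depends only on the fixed parameters of the statement in question, and never on the design. Note that $R=n^{o(1)}$.

Let $\Omega$ be a set with $1\le|\Omega|\le n$. Let $\Pi_1,\dots,\Pi_J$ be partitions of $\Omega$, each with at most $K$ cells. Suppose that $V_j\subset\mathbb R^\Omega$ is a direct sum, over the cells of $\Pi_j$, of subspaces of dimension at most $r$ that are supported on these cells. Put $W=V_1+\dots+V_J$. Products of vectors are taken pointwise, and a vector is identified with the corresponding diagonal matrix.

**Theorem 1.** *Fix $J,r\ge1$ and $\kappa\ge1$. There is a weight vector $\omega\in[0,1]^\Omega$, equal to one at no fewer than $|\Omega|/R$ points, with the following property. For every $\psi\in[\kappa^{-1},\kappa]^\Omega$, the orthogonal projection $P^\psi$ onto $\psi\omega W$ satisfies*

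$$\max_x\sum_y|P^\psi(x,y)|\le R,\qquad \max_{x,y}|P^\psi(x,y)|\le RK/|\Omega| .$$

No condition is placed on the angles between the spaces $V_j$. The theorem therefore replaces the norm equivalence in Lemma 1 of Lee, Mammen and Park (2012), which fails for general designs.

It is important that one weight vector serves all $\psi$. With a nonlinear link, the weights that occur in the error analysis depend on the unknown function and on the noise. The next result makes use of this uniformity. We write $P$ for $P^\psi$ with $\psi\equiv1$.

**Corollary 1.** *Let $G:\mathbb R\to\mathbb R$ be differentiable with $\kappa^{-1}\le G'\le\kappa$, and let $\omega$ be as in Theorem 1. For each $Y\in\mathbb R^\Omega$ the equations*

$$\sum_{x\in\Omega}\omega(x)^2\{Y(x)-G(\hat\theta(x))\}\,w(x)=0\qquad\text{for all }w\in W \tag{2.1}$$

*have a solution $\hat\theta\in W$, which is unique on the support of $\omega$. For every $\theta\in W$,*

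$$\|\omega(\hat\theta-\theta)\|_\infty\le\kappa R\,\big\|P\big(\omega\{Y-G(\theta)\}\big)\big\|_\infty .$$

The proof of Theorem 1 has three parts.

- We pass to a subset on which averaging over the partitions mixes quickly.
- We show that the projection equals a limited number of backfitting cycles plus a remainder with small trace.
- We choose the weights so that this remainder is spread evenly over the points.

The first part borrows from the decomposition of graphs into small-set expanders by Arora, Barak and Steurer (2010), and it yields an approximate tensorization of entropy in the sense of Caputo, Menz and Tetali (2015). The second resembles the connected-kernel equations of Weinberg and van Winter; see Reed and Simon (1978). The third extends the idea of reweighting to bound leverages, found in Forster (2002) and Cohen et al. (2015).

## 3. Estimation based on weighted quasi-likelihood

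We observe $Y_i=m(x_i)+\varepsilon_i$ at arbitrary points $x_1,\dots,x_n$. Repetitions are allowed. We make the following assumptions, in which the constants are known.

**(A1)** Each $f_j$ has derivatives up to order $\lceil s\rceil-1$ that are bounded by $L$. Those of the highest order are Hölder continuous with exponent $s-\lceil s\rceil+1$ and constant $L$.

**(A2)** The inverse link $G=g^{-1}$ is differentiable on $[-JL,JL]$, and $\kappa^{-1}\le G'\le\kappa$ there.

**(A3)** The errors $\varepsilon_i$ are independent and centered, and $E\exp(|\varepsilon_i|/\sigma)\le2$.

We extend $G$ linearly outside $[-JL,JL]$. The assumptions cover logistic, probit and Poisson regression, and they allow heteroscedasticity.

The estimator is computed in stages. Let $\Omega$ be the set of indices that have not yet been treated, and put $N=|\Omega|$ and $k=\lceil N^{1/(2s+q)}\rceil$.

1. Divide $[0,1]^q$ into $k^q$ equal cubes. Let $V_j$ consist of the vectors $(a_j(x_i)p(z_j(x_i)))_{i\in\Omega}$, where $p$ is a polynomial of degree at most $\lceil s\rceil-1$ on each cube.
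2. Take $\omega$ from Theorem 1, with $K=k^q$, and solve (2.1).
3. For each $i\in\Omega$ with $\omega(i)=1$, put $\hat\eta_i=\hat\theta(i)$ and $N_i=N$, and remove $i$ from $\Omega$.

At least one index is removed in each stage. The weights and the numbers $N_i$ depend only on the design.

**Theorem 2.** *Assume (A1)–(A3), let $0<\alpha<1$, and put $h_i=R\log(2/\alpha)\,N_i^{-\rho}$, with the constant in $R$ sufficiently large. Then, for every design,*

$$\Pr\big(|\hat\eta_i-\eta(x_i)|\le h_i\text{ for all }i\le n\big)\ge1-\alpha .$$

*For every $i\le n$, the $i$th largest of $h_1,\dots,h_n$ is at most $R\log(2/\alpha)\,i^{-\rho}$.*

The bound holds in finite samples and uniformly over the functions in (A1). Applying $G$ gives a band for $m$. Some wide intervals are unavoidable, since a design may contain isolated points. The theorem limits their number and identifies them before the responses are seen.

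## 4. Implementation

Equations (2.1) are the quasi-likelihood equations for the working variance function $1/g'$. Given the weights, they are solved by maximizing a concave function. Our construction of the weights uses a finite search and a fixed point theorem, and we do not claim a polynomial-time algorithm for it.

For the identity link the weights need not be computed. If $\omega(i)=1$, the vector $u(y)=P(i,y)\omega(y)$, extended by zero, satisfies

$$\sum_y u(y)w(y)=w(i)\ \text{ for all }w\in W,\qquad \|u\|_1\le R,\qquad\|u\|_2^2\le Rk^q/N_i .$$

One may therefore minimize $k^{-s}\|u\|_1+\|u\|_2$ subject to the first constraint, using the whole design and all $k\le\lceil n^{1/(2s+q)}\rceil$. For each $k$ this is a second-order cone program. The resulting linear estimators give bias-aware intervals of the type studied by Donoho (1994), and their lengths obey the bound of Theorem 2.

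## 5. Extension to random designs

Now let $X_1,\dots,X_n$ be independent with an arbitrary unknown law $\mu$, and let (A3) hold conditionally on the design. Draw a position uniformly from $\{1,\dots,n+1\}$. To estimate $\eta(x)$, insert $x$ into the sample at this position, give it the artificial response $G(0)$, and apply the procedure of Section 3. In doing so, round all values of $a_j$ and $z_j$ to a grid of mesh at most $n^{-1/\min(s,1)}$ and of that order. Let $\hat\eta(x)$ be the estimate at the inserted point, truncated to $[-JL,JL]$, and let $h(x)$ be its half-width.

**Theorem 3.** *Assume (A1)–(A3). If the constant in $R$ is sufficiently large, then, conditionally on the design and on the position,*

$$\Pr\big(|\hat\eta(x)-\eta(x)|\le h(x)\text{ for all }x\in\mathcal X\big)\ge1-\alpha .$$

*If $X\sim\mu$ is a new covariate, then for every $\mu$ and every $1\le i\le n$,*

$$\Pr\big(h(X)>R\log(2/\alpha)\,i^{-\rho}\big)\le i/n .$$

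**Corollary 2.** *For every $1\le p<\infty$,*

$$\sup_{\mu}\sup_{\eta}\Big(E\int|\hat\eta-\eta|^p\,d\mu\Big)^{1/p}\le R\,n^{-\min(\rho,\,1/p)} .$$

*No estimator attains a larger exponent, even for one function of $q$ variables with the identity link and Gaussian errors.*

The rate $n^{-\rho+o(1)}$ thus holds without design conditions up to $p=2+q/s$. For $p>2$, interpolation between the classical $L_2$ bound and boundedness gives only $n^{-2\rho/p}$.

## 6. Lower bounds

In this section the link is the identity and the errors are standard normal. We call a design point *$\delta$-hard* if there is a function $\eta$ satisfying (A1) that equals $\delta$ at this point, such that the laws of the data under $\eta$ and under the zero function are within total variation distance $1/4$. At such a point every estimator has error at least $\delta/2$ with probability at least $3/8$ under one of the two functions. Moreover, every interval with uniform coverage $0.9$ has length at least $\delta$ with probability more than $1/2$ under the zero function.

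**Theorem 4.** *There is a constant $c'>0$, depending only on $s$, $q$ and $L$, for which the following hold.*

*(a) Consider the additive model $\eta(x)=f_1(x_1)+f_2(x_2)+f_3(x_3)$ on $[0,1]^3$. For all large $n$ there is a design in which every point is $\delta$-hard for some*

$$\delta\ge n^{-s/(2s+1)}\exp(c'\sqrt{\log n}).$$

*(b) Consider the model $\eta=f_1$ on $[0,1]^q$. For each $i\le n$ there is a design in which $i$ points are $\delta$-hard for some $\delta\ge c'i^{-\rho}$.*

Part (b) shows that the profile $i^{-\rho}$ in Theorem 2 is optimal. Part (a) shows that the design-free pointwise error is of strictly larger order than the $L_2$ error. For three additive components, the smallest possible factor in Theorem 2 lies between $\exp(c'\sqrt{\log n})$ and $\exp\{C(\log n)^{1-c}\}$. We have not determined its exact order.

## Appendix: Technical details

### A.1. Preliminaries for the proof of Theorem 1

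The letters $S,T,U$ denote subsets of $\{1,\dots,J\}$. Given a subset of $\Omega$, join two of its points if they share a cell of $\Pi_j$ for some $j\in S$. We call the connected components its *$S$-cells*, and we write $j$ for $\{j\}$. For $x\in A\subset\Omega$, let $d_j^A(x)$ be the number of points of $A$ in the cell of $\Pi_j$ that contains $x$.

Fix $\gamma\in(0,1)$. Put $L_0=2^{J+1}(1+\log_2n)$, and let $B$ be the least power of two with $B^\gamma\ge L_0$.

**Lemma 1.** *There are a set $\Omega'\subset\Omega$ with $|\Omega'|\ge\frac12 n^{-2^{J+1}\gamma}|\Omega|$ and numbers $c_S$, for $S\ne\emptyset$, such that:*

*(i) every $S$-cell of $\Omega'$ has between $c_S/B$ and $c_S$ points;*

*(ii) for every nonempty $A\subset\Omega'$,*

$$\frac1{|A|}\sum_{x\in A}\prod_{j\in S}\frac{d_j^A(x)}{c_j}\le\Big(\frac{B|A|}{c_S}\Big)^{\gamma}.$$

**Proof.** We maintain a set $\Omega_0$ and numbers $c_S$ such that all $S$-cells of $\Omega_0$ have at most $c_S$ points. Initially $\Omega_0=\Omega$ and $c_S=n$. Remove sets $A$ of the following types from $\Omega_0$, one after another, for as long as possible.

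- Type $(S,0)$: $A$ is an $S$-cell of the current remainder and $|A|<c_S/B$.
- Type $(S,M)$: $A$ is a subset of the remainder that violates (ii), and $M$ is the power of two with $M\le c_S/|A|<2M$.

The left-hand side of (ii) is at most one. Hence, for the second type, $M\ge B$ and that left-hand side exceeds $M^{-\gamma}$.

If at least half of $\Omega_0$ remains, we take the remainder as $\Omega'$ and stop. Otherwise, since there are at most $L_0/2$ types, the removed sets of one type cover at least $|\Omega_0|/L_0$ points.

If this type is $(S,0)$, let $\Omega_1$ be the union of these sets and put $M=B$. The $S$-cells of $\Omega_1$ are the sets themselves.

If the type is $(S,M)$, let every cell $F$ of every $\Pi_j$, $j\in S$, independently select at most one of these sets, selecting $A$ with probability $|A\cap F|/c_j$. These probabilities sum to at most one. Retain $x\in A$ if, for every $j\in S$, its cell in $\Pi_j$ selects $A$. The expected number of retained points is at least $M^{-\gamma}|\Omega_0|/L_0$. Let $\Omega_1$ be an outcome of at least this size. Two retained points that share such a cell belong to the same set $A$.

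In both cases $|\Omega_1|\ge M^{-2\gamma}|\Omega_0|$, and all $S$-cells of $\Omega_1$ have at most $c_S/M$ points. Replace $\Omega_0$ by $\Omega_1$ and $c_S$ by $c_S/M$, and start again. Every $c_S$ stays at least one, so the product of all the factors $M$ is at most $n^{2^J}$. The procedure therefore stops, and the size bound follows. ∎

From now on we work on $\Omega'$. Let $F_S(x)$ be the $S$-cell of $x$. Let $E_S$ be the matrix that averages over $S$-cells, so that $E_S(x,y)=1/|F_S(x)|$ for $y\in F_S(x)$. We write $\mathrm H$ for Shannon entropy. For a probability vector $\nu$ and $x\sim\nu$, define

$$D_\nu(S)=\mathrm H(\nu E_S)-\mathrm H(\nu)=E\log|F_S(x)|-\mathrm H(x\mid F_S(x)),\qquad D_\nu(\emptyset)=0 .$$

This quantity is nonnegative and increasing in $S$.

**Lemma 2.** *With $b=3J\gamma^{-1}\log B$, we have $D_\nu(S)\le\gamma^{-1}\sum_{j\in S}D_\nu(j)+b$.*

**Proof.** Both sides are averages over $S$-cells, so we may assume that $\nu$ is supported on one $S$-cell. Given $x\sim\nu$, draw $\tau$ uniformly from $(0,\nu(x))$ and put $A=\{y:\nu(y)>\tau\}$. Given $A$, the point $x$ is uniform on $A$.

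Rank the points by decreasing probability. Then $|A|\ge\operatorname{rank}(x)$, and Jensen's inequality bounds the mutual information by

$$I(x;A)=\mathrm H(\nu)-E\log|A|\le E\log\frac1{\nu(x)\operatorname{rank}(x)}\le\log(1+\log n)\le\log B .$$

It follows that $\mathrm H(x\mid F_j(x))\le E\log d_j^A(x)+\log B$. By Lemma 1(i),

$$D_\nu(j)\ge E\log\{c_j/d_j^A(x)\}-2\log B .$$

Sum over $j\in S$, and apply Jensen's inequality given $A$ and then Lemma 1(ii). Since $E\log|A|\le\mathrm H(\nu)$, we get

$$\sum_{j\in S}D_\nu(j)+2J\log B\ge\gamma E\log\frac{c_S}{B|A|}\ge\gamma\{D_\nu(S)-\log B\}.\qquad∎$$

**Lemma 3.** *Let $\Gamma=E_{U_1}\cdots E_{U_m}$, with nonempty sets $U_l\subset S$. Suppose that the sequence $(U_l)$ splits into $t$ consecutive blocks, each with union $S$. Then $\Gamma\le\Lambda_tE_S$ entrywise, where*

$$\log\Lambda_t=(J/\gamma)^J\,(2t^{-1}\log n+Jb).$$

**Proof.** Fix $x,y$ with $\Gamma(x,y)>0$. They lie in the same $S$-cell $F$. We may assume that $\Gamma(x,y)>1/n$, since otherwise the bound is immediate.

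Consider the Markov chain that starts at $x_0=x$ and has transition matrices $E_{U_l}$, conditioned on $x_m=y$. Let $\nu_l$ be the law of $x_l$, and put $\beta_l=D_{\nu_l}(U_l)$ and $\beta_l'=D_{\nu_{l-1}}(U_l)$. The entropy of the path equals

$$\log\Gamma(x,y)+\sum_lE\log|F_{U_l}(x_l)| .$$

It is at most $\sum_l\mathrm H(x_l\mid F_{U_l}(x_l))$, because $x_{l-1}$ determines $F_{U_l}(x_l)$. Therefore

$$\sum_l\beta_l\le-\log\Gamma(x,y)\le\log n .$$

For $T\supset U_l$ we have $\nu_{l-1}E_T=\nu_lE_T$, so that

$$D_{\nu_l}(T)-D_{\nu_{l-1}}(T)=\mathrm H(\nu_{l-1})-\mathrm H(\nu_l)=\beta_l-\beta_l' . \tag{A.1}$$

As $\mathrm H(\nu_0)=\mathrm H(\nu_m)=0$, this gives $\sum\beta_l=\sum\beta_l'$ and $\mathrm H(\nu_p)\le\sum\beta_l'$ for every $p$. Consequently,

$$-\log\Gamma(x,y)\ge\mathrm H(\nu_p)=\log|F|-D_{\nu_p}(S)\qquad\text{for every }p. \tag{A.2}$$

In one of the $t$ blocks, the sum of $\beta_l+\beta_l'$ is at most $2t^{-1}\log n$. Run through this block. Let $T$ be the union of the sets met so far in the block, and track $v=D_{\nu_l}(T)$, which is initially zero.

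By (A.1), a step that does not enlarge $T$ increases $v$ by at most $\beta_l$. By Lemma 2 and (A.1), a step that enlarges $T$ replaces $v$ by at most $(J/\gamma)(v+\beta_l')+b+\beta_l$. There are at most $J$ steps of the latter kind. At the end of the block we thus have $D_{\nu_p}(S)\le\log\Lambda_t$, and (A.2) completes the proof. ∎

**Lemma 4.** *Let $\varphi_1,\dots,\varphi_M$ be real functions on $\Omega'\times[0,1]^{\Omega'}$ such that $\varphi_l(x,\cdot)$ is continuous at each $\omega$ with $\omega(x)>0$. Suppose that the following holds for every $l$ and $\omega$: if $\varphi_m\le1$ on the support of $\omega$ for all $m<l$, then $\varphi_l\ge1$ at no more than $N_0$ points of this support.*

*Then there is an $\omega$ that equals one outside a set of at most $MN_0$ points, and on whose support all the $\varphi_l$ are at most one.*

**Proof.** We prove the following statement for $l=0,\dots,M$. For any $\epsilon_{l+1},\dots,\epsilon_M\in(0,1)$, there are $u\in[0,1]^{\Omega'}$, with $u<1$ at no more than $lN_0$ points, and $v_m\in[\epsilon_m,1]^{\Omega'}$ for $m>l$, such that at each point in the support of $\omega=u\prod_{m>l}v_m$:

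- $\varphi_m\le1$ for $m\le l$;
- for $m>l$, $v_m>\epsilon_m$ implies $\varphi_m\le1$, and $v_m<1$ implies $\varphi_m\ge1$.

For $l=0$, take $u\equiv1$. Apply Brouwer's theorem to the map that sends $v_m(x)$ to $v_m(x)+1-\varphi_m(x,\omega)$, truncated to $[\epsilon_m,1]$. The map is continuous because $\omega>0$, and a fixed point has the required properties.

Suppose that the statement holds for $l-1$. By the hypothesis of the lemma, $v_l<1$ at no more than $N_0$ of the points where $u=1$. Hence $uv_l<1$ at no more than $lN_0$ points. Let $\epsilon_l\to0$ along a sequence for which $uv_l$ and the $v_m$, $m>l$, converge. Take the limit of $uv_l$ as the new $u$.

At a point in the support of the limiting $\omega$, we eventually have $v_l\ge\omega>\epsilon_l$, and so $\varphi_l\le1$. At such a point all the $\varphi_m$ converge, and all the implications pass to the limit. This proves the statement for $l$. The case $l=M$ is the lemma. ∎

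### A.2. Proof of Theorem 1

**Step 1: notation.** Put

$$\zeta=2\lceil(\log n)^c\rceil,\qquad\gamma=1/\zeta,\qquad t_\ell=\zeta^{(J+1)2^{J-\ell}}\quad(1\le\ell\le J).$$

The $t_\ell$ are even, $t_{\ell-1}=t_\ell^2$, and $t_1\zeta^2\le C(\log n)^{1/2}$. Take $\Omega'$ from Lemma 1. All weights will vanish outside $\Omega'$, and we restrict all vectors to $\Omega'$. Since $b\le C\zeta^2\log(1+\log n)$, we have

$$\log\Lambda_{t_\ell}\le C\zeta^J(\log n)/t_\ell . \tag{A.3}$$

For given $\omega$ and $\psi$, let $P_S^\psi$ be the orthogonal projection onto $W_S^\psi=\psi\omega\sum_{j\in S}V_j$, with $P^\psi_\emptyset=0$. It is block diagonal with respect to the $S$-cells. We omit the superscript when $\psi\equiv1$.

The matrix $\psi P_S\psi$ has range $W_S^\psi$. Its nonzero eigenvalues are those of $P_S\psi^2P_S$, which are at least $\kappa^{-2}$. Hence, in the positive semidefinite order,

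$$P_S^\psi\preceq\kappa^2\,\psi P_S\psi . \tag{A.4}$$

For $|S|=\ell$, write $S=\{j_1<\dots<j_\ell\}$ and define

$$Q_j^\psi=I-P^\psi_{S\setminus j},\qquad M^\psi=Q^\psi_{j_1}\cdots Q^\psi_{j_\ell}Q^\psi_{j_\ell}\cdots Q^\psi_{j_1},\qquad H_S^\psi=(M^\psi)^{t_\ell}P_S^\psi .$$

The matrix $M^\psi$ is a symmetric backfitting cycle. It is a positive semidefinite contraction, it preserves $W_S^\psi$, and it is the identity on the orthogonal complement. Therefore $0\preceq H_S^\psi\preceq I$ and

$$P_S^\psi=I-(M^\psi)^{t_\ell}+H^\psi_S=\sum_{l=1}^{2\ell t_\ell}P^\psi_{S\setminus i_l}Z_l^\psi+H_S^\psi . \tag{A.5}$$

The second equality follows by telescoping. In it, $i_l\in S$, and $Z_l^\psi$ is a product of at most $2\ell t_\ell$ of the matrices $Q_j^\psi$.

With constants $\tau_\ell$ to be chosen below, put

$$\varphi_S(x,\omega)=|F_S(x)|\,H_S(x,x)/\tau_{|S|} .$$

This function vanishes when $\omega(x)=0$.

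We check that it is continuous at every $\omega_0$ with $\omega_0(x)>0$. Let $\omega\to\omega_0$, and pass to a subsequence along which all the projections $P_T$ converge. Write $V_T=\sum_{j\in T}V_j$. The limit of the spaces $\omega V_T$ contains $\omega_0V_T$. The restriction of each of its elements to the support of $\omega_0$ lies in $\omega_0V_T$. The limit is therefore the sum of $\omega_0V_T$ and a space supported on $\{\omega_0=0\}$. All limiting projections are block diagonal for this splitting of $\Omega'$. As $H_S$ is a polynomial in the projections, $H_S(x,x)$ converges to its value at $\omega_0$.

**Step 2: the induction hypothesis.** A *word over $S$* is a product of matrices $E_U$ with $\emptyset\ne U\subset S$. It *contains $j$* if $j\in U$ for one of its factors. Words are doubly stochastic, and the empty word is $I$. We write $|\cdot|$ for the entrywise absolute value of a matrix. For numbers $1\le R_1\le R_2\le\cdots$, consider the following property of $\omega$.

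**(D$_\ell$)** For every $\psi$, every $S$ with $|S|\le\ell$ and every $j\in S$, the matrix $|P^\psi_S-P^\psi_{S\setminus j}|$ is bounded entrywise by $R_\ell$ times a convex combination of words over $S$ that contain $j$.

We choose $\tau_\ell$ and $R_\ell$, independently of $\omega$, so that two claims hold.

- (a) Under (D$_{\ell-1}$), for each $S$ with $|S|=\ell$, we have $\varphi_S\ge1$ at no more than $2^{-J-1}|\Omega'|$ points.
- (b) If, in addition, $\varphi_S\le1$ for all $S$ with $|S|=\ell$, then (D$_\ell$) holds.

For $\ell=1$ we have $H_j=P_j$, whose trace on each cell is at most $r$. Markov's inequality gives (a) with $\tau_1=2^{J+1}r$. If $\varphi_j\le1$, then (A.4) gives $P_j^\psi(x,x)\le\kappa^4\tau_1/|F_j(x)|$. Positive semidefiniteness yields $|P_j^\psi|\le\kappa^4\tau_1E_j$. This is (b) with $R_1=\kappa^4\tau_1$.

Now let $|S|=\ell\ge2$ and assume (D$_{\ell-1}$). Put

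$$t=t_\ell=2u,\qquad\Lambda=\Lambda_t,\qquad A=(\ell R_{\ell-1})^{\ell t}.$$

By telescoping, $|P^\psi_{S\setminus j}|$ and $|Q_j^\psi|$ are bounded by $\ell R_{\ell-1}$ times convex combinations of words. In particular, the absolute row sums of $(M^\psi)^u$ are at most $A$.

**Step 3: proof of (a).** For distinct $i,j\in S$, let $\Delta^\psi_{ij}=P^\psi_{S\setminus i}-P^\psi_{S\setminus\{i,j\}}$. Since $Q_j^\psi$ annihilates $W^\psi_{S\setminus\{i,j\}}$, we have

$$Q_j^\psi P^\psi_{S\setminus i}=Q_j^\psi\Delta^\psi_{ij}=P^\psi_{S\setminus i}\Delta^\psi_{ij}-P^\psi_{S\setminus j}\Delta^\psi_{ij},\qquad Q_j^\psi P^\psi_{S\setminus j}=0 . \tag{A.6}$$

Let $\Sigma^\psi$ be the block row $(P^\psi_{S\setminus i})_{i\in S}$, whose range is $W_S^\psi$. Let $\tilde Q^\psi_j$ be the $\ell\times\ell$ block matrix with $\Delta^\psi_{ij}$ in position $(i,i)$ and $-\Delta^\psi_{ij}$ in position $(j,i)$, for each $i\ne j$, and with zeros elsewhere. Then (A.6) says that $Q_j^\psi\Sigma^\psi=\Sigma^\psi\tilde Q_j^\psi$. Define $\tilde M^\psi$ from the $\tilde Q_j^\psi$ in the same way as $M^\psi$. We get

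$$M^\psi\Sigma^\psi=\Sigma^\psi\tilde M^\psi . \tag{A.7}$$

Each block of $(\tilde M^\psi)^u$ is a sum of at most $\ell^{\ell t}$ products of $\ell t$ factors $\pm\Delta^\psi_{ij}$. In each product, the second index $j$ runs through $S$ exactly $t$ times. By (D$_{\ell-1}$) and Lemma 3,

$$\big|[(\tilde M^\psi)^u]_{i'i}\big|\le A\Lambda E_S\qquad\text{for all }i,i'\in S. \tag{A.8}$$

Take $\psi\equiv1$ and restrict all matrices to one $S$-cell $F$. By (A.7), the restriction of $M$ to $W_S$ is similar to the map induced by $\tilde M$ on the quotient by $\ker\Sigma$. Its eigenvalues $\lambda$ are therefore eigenvalues of $\tilde M$, with multiplicities. The sum of the squared moduli of the eigenvalues of a matrix is at most its squared Frobenius norm. Hence (A.8) gives

$$\sum_{x\in F}H_S(x,x)=\sum\lambda^{2u}\le\|\tilde M^u\|_{\rm Frob}^2\le\ell^2A^2\Lambda^2 .$$

Claim (a) follows from Markov's inequality with $\tau_\ell=2^{J+1}\ell^2A^2\Lambda^2$.

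**Step 4: proof of (b).** Assume that $\varphi_S\le1$, and fix $\psi$ and a point $x$ in an $S$-cell $F$. We have $H_S^\psi=(M^\psi)^uP_S^\psi(M^\psi)^u$. By (A.4), $H_S^\psi(x,x)$ is at most $\kappa^2$ times the squared Euclidean norm of row $x$ of $(M^\psi)^u\psi P_S$.

Expand $P_S$ by (A.5) with $\psi\equiv1$, and use $\psi P_{S\setminus i}=P^\psi_{S\setminus i}\psi P_{S\setminus i}$. This gives

$$(M^\psi)^u\psi P_S=\sum_{l=1}^{2\ell t}\big\{(M^\psi)^uP^\psi_{S\setminus i_l}\big\}\big\{\psi P_{S\setminus i_l}Z_l\big\}+(M^\psi)^u\psi H_S .$$

By (A.7) and (A.8), the first factor in each summand has entries at most $\ell^2R_{\ell-1}A\Lambda/|F|$ in absolute value on $F$. The second factor has spectral norm at most $\kappa$. Since $H_S^2\preceq H_S$, each row of $H_S$ in $F$ has Euclidean norm at most $(\tau_\ell/|F|)^{1/2}$. Row $x$ of the last term therefore has norm at most $A\kappa(\tau_\ell/|F|)^{1/2}$. Altogether,

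$$H_S^\psi(x,x)\le Ct^2A^4\Lambda^2/|F|,\qquad\text{and so}\qquad|H_S^\psi|\le Ct^2A^4\Lambda^2E_S .$$

Now apply (A.5) and (A.6) with the given $\psi$. For $j\in S$,

$$P_S^\psi-P^\psi_{S\setminus j}=Q_j^\psi P_S^\psi=\sum_{l:\,i_l\ne j}Q_j^\psi\Delta^\psi_{i_lj}Z_l^\psi+Q_j^\psi H_S^\psi .$$

Every term is dominated by words that contain $j$, through $\Delta^\psi_{i_lj}$ or through $E_S$. Thus (D$_\ell$) holds with $R_\ell=Ct^2A^5\Lambda^2$.

**Step 5: conclusion.** Order the nonempty sets $S$ by increasing cardinality. Claims (a) and (b) verify the hypothesis of Lemma 4 with $N_0=2^{-J-1}|\Omega'|$. We obtain a weight vector that equals one on at least half of $\Omega'$ and satisfies (D$_J$).

The recursion of Step 4 gives

$$\log R_\ell\le Ct_\ell(1+\log R_{\ell-1})+2\log\Lambda_{t_\ell}.$$

By (A.3), the identity $t_{\ell-1}=t_\ell^2$ and induction, $\log R_\ell\le C\zeta^J(\log n)/t_\ell$. In particular,

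$$\log R_J\le C(\log n)/\zeta\le C(\log n)^{1-c}.$$

The quantities $B$ and $|\Omega|/|\Omega'|$ are also at most $R$.

Finally, telescoping shows that $|P^\psi|$ is bounded by $JR_J$ times a convex combination of nonempty words. This gives the bound on the row sums. By Lemma 1(i), every $j$-cell has at least $c_j/B\ge|\Omega'|/(KB)$ points. All entries of a nonempty word are therefore at most $KB/|\Omega'|$, which gives the bound on the entries. ∎

### A.3. Proof of Corollary 1

Equations (2.1) are the first-order conditions for maximizing

$$\sum_x\omega(x)^2\Big\{Y(x)\theta(x)-\int_0^{\theta(x)}G\Big\}$$

over $\theta\in W$. This function is strongly concave in the restriction of $\theta$ to the support of $\omega$. Existence and uniqueness follow.

Put $e=\hat\theta-\theta$ and $\xi=P(\omega\{Y-G(\theta)\})$. By the mean value theorem, $G(\hat\theta)-G(\theta)=\psi^2e$ for some $\psi\in[\kappa^{-1/2},\kappa^{1/2}]^\Omega$. By (2.1), the vector $\psi^2\omega e-\xi$ is orthogonal to $\omega W$. Equivalently, $\psi\omega e-\xi/\psi$ is orthogonal to $\psi\omega W$.

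Since $\psi\omega e\in\psi\omega W$, we get $\psi\omega e=P^\psi(\xi/\psi)$. Theorem 1 now gives $\|\omega e\|_\infty\le\kappa R\|\xi\|_\infty$. ∎

### A.4. Proofs of Theorems 2 and 3 and Corollary 2

**Proof of Theorem 2.** Consider a stage with $|\Omega|=N$. Taylor expansion on each cube gives $\theta\in W$ with

$$\max_{i\in\Omega}|\theta(i)-\eta(x_i)|\le Ck^{-s}\le CN^{-\rho}.$$

Then $Y-G(\theta)=\varepsilon+\beta$, where $\|\beta\|_\infty\le CN^{-\rho}$. Theorem 1 yields $\|P(\omega\beta)\|_\infty\le RN^{-\rho}$.

Each coordinate of $P(\omega\varepsilon)$ is a linear form in the errors with nonrandom coefficients. The squared norm of the coefficient vector at coordinate $y$ is at most

$$P(y,y)\le Rk^q/N\le RN^{-2\rho}.$$

By (A3) and Bernstein's inequality, $\Pr(|\sum u_i\varepsilon_i|>C\sigma\|u\|_2v)\le2e^{-v}$ for every vector $u$ and every $v\ge1$. There are at most $n^2$ linear forms over all stages. Take $v=\log(2n^2/\alpha)$. With probability at least $1-\alpha$, we then have in every stage

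$$\big\|P(\omega\{Y-G(\theta)\})\big\|_\infty\le R\log(2/\alpha)N^{-\rho}.$$

Corollary 1 gives the coverage statement at the points with $\omega(i)=1$.

At most $N$ indices have $N_i\le N$. The $i$th smallest of $N_1,\dots,N_n$ is therefore at least $i$, which proves the second statement. ∎

**Proof of Theorem 3.** Condition on the design and on the position. Rounding changes the right-hand side of (1.1) by at most $C/n$, and this can be included in $\beta$.

The artificial response differs from $m(x)$ by at most $\kappa JL$. By the entry bound in Theorem 1, it changes each coordinate of $P(\omega\{Y-G(\theta)\})$ by at most $Rk^q/N\le RN^{-\rho}$.

The linear forms in the errors depend on $x$ only through its rounded values, of which there are at most $n^C$. We may thus take $v=\log(2n^C/\alpha)$ in the preceding proof and obtain coverage for all $x$ simultaneously.

Now let $X\sim\mu$. The enlarged list of covariates is an i.i.d. sample of size $n+1$, and the position of $X$ is uniform and independent of this list. Hence $h(X)$ is a uniformly chosen one of the $n+1$ half-widths. Fewer than $i$ of these exceed $R\log(2/\alpha)i^{-\rho}$. ∎

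**Proof of Corollary 2.** Take $\alpha=1/n$. By the preceding proof,

$$E\int|\hat\eta-\eta|^pd\mu\le\frac{R^p}{n+1}\sum_{i=1}^{n+1}i^{-p\rho}+\frac{(2JL)^p}{n}\le R^p\,n^{-\min(p\rho,1)} .$$

The lower bound $n^{-\rho}$ for the uniform design is due to Stone (1982). For the lower bound $n^{-1/p}$, let $\mu$ have two fixed atoms, one of which has mass $1/n$. With probability at least $1/4$ this atom is not observed, and $\eta$ can be changed there by a constant amount. ∎

### A.5. Proof of Theorem 4

**Proof of (a).** Put

$$\ell=\lfloor c_1\sqrt{\log n}\rfloor,\qquad d=\lceil2^{\ell/s}\rceil,\qquad k=\lfloor(n/d)^{1/(2s+1)}\rfloor .$$

If $c_1>0$ is small enough, then $k\ge4(2d)^{2\ell+3}$ for all large $n$.

We use the classical greedy construction of a hypergraph with large girth. Take three classes of vertices, each labeled $1,\dots,k$. Add triples with one vertex in each class, always choosing vertices of degree less than $d$ whose mutual distances exceed $2\ell+2$. A ball of radius $2\ell+2$ has at most $k/4$ vertices. While there are fewer than $kd/2$ triples, each class has more than $k/2$ vertices of degree less than $d$, so that a further triple can be added. We obtain $N=\lceil kd/2\rceil$ triples with no cycle of length at most $2\ell+3$.

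To a triple $e=(v_1,v_2,v_3)$ we assign the point

$$x(e)=\Big(\frac{v_1-1/2}{k}+\frac{p(e)}{4kd},\ \frac{v_2-1/2}{k},\ \frac{v_3-1/2}{k}\Big),$$

where $p(e)\in\{1,\dots,d\}$ enumerates the triples that contain $v_1$. The design repeats each of these points $\lfloor n/N\rfloor$ or $\lceil n/N\rceil$ times.

Fix a triple $e_0$. For a vertex $v$ at distance $l\le\ell$ from $e_0$, put $u(v)=(-1/2)^l/3$. Put $u(v)=0$ for all other vertices, and let $u(e)=\sum_{v\in e}u(v)$. Then $u(e_0)=1$.

Suppose that $e\ne e_0$ has distance $l<\ell$ from $e_0$. As there are no short cycles, $e$ has one vertex at distance $l$ and two at distance $l+1$. Hence $u(e)=0$. All remaining triples satisfy $|u(e)|\le2^{-\ell}$.

Let $\phi$ be a smooth function that equals one on $[-1/4,1/4]$ and is supported in $(-1/2,1/2)$. Put $\delta=c_2k^{-s}$ and

$$f_j(t)=\delta\sum_{v\text{ in class }j}u(v)\,\phi(kt-v+1/2)\;-\;\mathbf 1\{j=1\}\,\delta\sum_{e\ne e_0}u(e)\,\phi\big(4kd\{t-x_1(e)\}\big).$$

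Within each sum the supports are disjoint. The Hölder norm of $f_j$ is thus at most

$$C\delta\{k^s+2^{-\ell}(kd)^s\}\le Cc_2,$$

and (A1) holds for small $c_2$.

The resulting $\eta$ equals $\delta$ at $x(e_0)$ and vanishes at all other design points. The Kullback–Leibler divergence from the zero function is at most

$$\delta^2n/N\le2c_2^2\,n/(dk^{2s+1})\le Cc_2^2 .$$

By Pinsker's inequality, $x(e_0)$ is $\delta$-hard for small $c_2$. Since $\delta\ge c_2(d/n)^{s/(2s+1)}$ and $d\ge2^{\ell/s}$, the assertion follows.

**Proof of (b).** Place $i$ points at distinct nodes of a grid of mesh $1/(2\lceil i^{1/q}\rceil)$ in $[0,1/2]^q$, and place the others at $(1,\dots,1)$. Around any of the first $i$ points, take a smooth bump of radius $h=i^{-1/(2s+q)}/4$ and height $c_2h^s$. For small $c_2$ it satisfies (A1). Its support contains at most $Cih^q$ design points, so the Kullback–Leibler divergence is at most $Cc_2^2\,ih^{2s+q}\le Cc_2^2$. Pinsker's inequality completes the proof. ∎

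## References

Armstrong, T. B. and Kolesár, M. (2018). Optimal inference in a class of regression models. *Econometrica* **86**.

Arora, S., Barak, B. and Steurer, D. (2010). Subexponential algorithms for unique games and related problems. *Proc. FOCS*.

Caputo, P., Menz, G. and Tetali, P. (2015). Approximate tensorization of entropy at high temperature. *Ann. Fac. Sci. Toulouse Math.* **24**.

Cohen, M. B., Lee, Y. T., Musco, C., Musco, C., Peng, R. and Sidford, A. (2015). Uniform sampling for matrix approximation. *Proc. ITCS*.

Donoho, D. L. (1994). Statistical estimation and optimal recovery. *Ann. Statist.* **22**.

Ferrere, B., Gamboa, F. and Loubes, J.-M. (2026). Minimax additive regression under unknown dependent designs. arXiv:2609.39212.

Forster, J. (2002). A linear lower bound on the unbounded error probabilistic communication complexity. *J. Comput. System Sci.* **65**.

Gaïffas, S. (2005). Sharp estimation in sup norm with random design. arXiv:math/0509634.

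Gregory, K., Mammen, E. and Wahl, M. (2021). Statistical inference in sparse high-dimensional additive models. *Ann. Statist.* **49**.

Horowitz, J. L. and Mammen, E. (2004). Nonparametric estimation of an additive model with a link function. *Ann. Statist.* **32**.

Kim, D. and Choi, C. (2026). Simultaneous inference for additive regression. arXiv:2610.41442.

Lattimore, T., Szepesvári, C. and Weisz, G. (2020). Learning with good feature representations in bandits and in RL with a generative model. *Proc. ICML*.

Lee, Y. K., Mammen, E. and Park, B. U. (2012). Flexible generalized varying coefficient regression models. *Ann. Statist.* **40**, 1906–1933.

Mammen, E., Linton, O. and Nielsen, J. (1999). The existence and asymptotic properties of a backfitting projection algorithm under weak conditions. *Ann. Statist.* **27**.

Reed, M. and Simon, B. (1978). *Methods of Modern Mathematical Physics IV: Analysis of Operators*. Academic Press.

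Schild, A., Rao, S. and Srivastava, N. (2018). Localization of electrical flows. *Proc. SODA*.

Stone, C. J. (1982). Optimal global rates of convergence for nonparametric regression. *Ann. Statist.* **10**.

Stone, C. J. (1985). Additive regression and other nonparametric models. *Ann. Statist.* **13**.

Stone, C. J. (1986). The dimensionality reduction principle for generalized additive models. *Ann. Statist.* **14**.

van de Geer, S. (2000). *Empirical Processes in M-Estimation*. Cambridge Univ. Press.

Yu, K., Park, B. U. and Mammen, E. (2008). Smooth backfitting in generalized additive models. *Ann. Statist.* **36**.
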